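\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\ZZ}{{\mathbb Z}}\nc{\QQ}{{\mathbb Q}}\nc{\KK}{{\mathbb K}}\nc{\FF}{{\mathbb F}}
\nc{\Hopf}{\underline{\mathrm{Hopf}}}
\nc{\QH}{\underline{\mathrm{QH}}}\nc{\PH}{\underline{\mathrm{PH}}}
\nc{\SC}{\mathrm{SC}}\nc{\BrCom}{\mathrm{BrCom}}\nc{\Com}{\mathrm{Com}}
\nc{\iCom}{\mathrm{iCom}}\nc{\id}{\mathrm{id}}\nc{\op}{\mathrm{op}}
\nc{\gr}{\operatorname{gr}}\nc{\End}{\operatorname{End}}
\nc{\Prim}{\operatorname{Prim}}\nc{\grt}{\mathfrak{grt}}
\nc{\A}{\mathfrak a}\nc{\cC}{\mathcal C}\nc{\cL}{\mathcal L}
\nc{\cO}{\mathcal O}\nc{\cP}{\mathcal P}\nc{\La}{\Lambda}
\nc{\wh}{\widehat}\nc{\eps}{\epsilon}\nc{\vp}{\varphi}
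\nc{\lb}[1]{\langle #1\rangle}
\nc{\Pf}{{\em Proof.} }\nc{\eop}{\hfill\qed\medskip}

\begin{document}

\title{Invertible quantization functors over commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, universal quantization is an isomorphism between a quantum and a classical prop. We determine the base rings over which such an isomorphism exists. Given a commutative ring $R$ and $\hbar\in R$, the completed props of quasicommutative and of Poisson Hopf algebras are related by a quantization isomorphism if and only if, for each prime $p$, $\hbar^{p-1}$ is $p$ times an element with divided powers. Over a complete discrete valuation ring with odd residue characteristic $p$, the resulting functor is an equivalence between Lie bialgebras and QUE algebras exactly when $v(\hbar)>v(p)$. We also show that in even degrees, the least possible denominators of a rational Drinfeld associator are the Minkowski numbers.
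\end{abstract}

\maketitle

\section{Introduction}

A universal quantization expresses the operations of a quantum object by those of a classical one. It is therefore a morphism from a quantum prop to a completed classical prop. For Lie bialgebras over a field $\KK$ of characteristic zero, such morphisms were constructed by Etingof and Kazhdan \cite{EK1,EK2}. Enriquez and Etingof \cite{EE} deduced from Hensel's lemma that each of them is an isomorphism. Each therefore gives an equivalence between Lie bialgebras over $\KK[[\hbar]]$ and quantized universal enveloping (QUE) algebras.

These morphisms have since been classified up to homotopy by Merkulov and Willwacher \cite{MW}. Pulmann and \v Severa \cite{PS} extended the construction to all Poisson Hopf algebras, and the argument of \cite{EE} applies to their morphism as well. In all of these results the base ring contains $\QQ$.

The purpose of this paper is to replace this hypothesis by a necessary and sufficient one. Let $R$ be any commutative ring and let $\hbar\in R$. Our main result (Theorem \ref{thm:main}) is that a quantization morphism for Poisson Hopf algebras exists over $(R,\hbar)$ if and only if
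\begin{equation}\label{star}
\text{for each prime $p$, \ $\hbar^{p-1}=pw$ for some $w\in R$ having divided powers.}
\end{equation}
It is then an isomorphism. No flatness or conilpotency is assumed. If $R$ is torsion-free, (\ref{star}) says that $\hbar^n$ is divisible by the $n$th Minkowski number $M(n)=2,24,48,5760,\ldots$ for all $n\geq1$.

We apply this in three situations. Valuations are normalized by $v(p)=1$.

(1) Over a complete valuation ring of rank one and mixed characteristic, quantization and dequantization converge when $v(\hbar)>p/(p-1)^2$. For no other $\hbar$ is there a convergent universal formula.

(2) In characteristic $p$, a universal formula exists exactly when $\hbar^{p-1}=0$. It is then an equivalence of categories.

(3) Over a complete discrete valuation ring with $p$ odd, Lie bialgebras embed fully into quasicocommutative Hopf algebras in the range (1). The embedding is an equivalence with QUE algebras if and only if $v(\hbar)>1$ (Theorem \ref{thm:QUE}).

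For existence, we use the construction of \cite{PS} and the $p$-adic associators of Alekseev, Podkopaeva and \v Severa \cite{APS}. These authors obtained rational associators with a weaker bound than their $p$-adic one. They also asked whether the $p$-adic bound is optimal, and showed that it is in degree $p-1$. We prove that it is attained over $\QQ$, and that it is optimal in all even degrees (Theorem \ref{thm:assoc}). The necessity of (\ref{star}) is proved without associators, by testing an arbitrary formula on one Poisson Hopf algebra. The last section gives a $\ZZ$-basis of the classical prop, which is what allows $R$ to have torsion.

Our negative results concern formulas which apply to all Poisson Hopf algebras. They do not exclude a larger domain of convergence for an individual algebra, or for enveloping algebras alone. We do not treat the quasitriangular and Yang--Baxter problems of \cite{EE}.

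\section{The formalism of props over a ring}

\subsection{The prop $\Hopf$ and related props}

We use props as in \cite[Section 2]{EE}, over any commutative ring. The bidegree $(k,l)$ means $k$ inputs and $l$ outputs. Let $\Hopf$ be the prop over $\ZZ$ of Hopf algebras with invertible antipode, with generators $m,\eta,\Delta,\eps,S^{\pm1}$.

The prop $\QH$ of {\it quasicommutative Hopf algebras} is obtained from $\Hopf\otimes\ZZ[\hbar]$ by adjoining a generator $P$ of bidegree $(2,1)$. We write $P(a\otimes b)=\{a,b\}$. The relations are antisymmetry, the Jacobi identity, and, in Sweedler's notation,
\begin{equation}\label{rel}
\begin{gathered}
ab-ba=\hbar\{a,b\},\qquad \{a,bc\}=\{a,b\}c+b\{a,c\},\\
\Delta\{a,b\}=\{a_1,b_1\}\otimes a_2b_2+b_1a_1\otimes\{a_2,b_2\}.
\end{gathered}
\end{equation}
They imply $\{a,1\}=0$ and $\eps\{a,b\}=0$. When $\hbar$ can be cancelled, all of them follow from $ab-ba=\hbar\{a,b\}$.

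The quotient $\PH=\QH/(\hbar)$ is the prop of Poisson Hopf algebras. It is graded by the number of brackets, $\PH=\oplus_n\PH_n$. We will use the following fact, proved in Proposition \ref{prop:free} independently of the other sections: {\it the $\ZZ$-modules $\PH_n(k,l)$ are free}.

The opposite props of $\PH$ and $\QH$ govern co-Poisson and quasicocommutative Hopf algebras, which are the objects considered in \cite{EE}. Our statements on props apply to them by reversing arrows.

\subsection{Completions}

For a pair $(R,\hbar)$, set $\QH_R=\QH\otimes_{\ZZ[\hbar]}R$ and $\PH_R=\PH\otimes R$. Let $F^n\subset\QH_R$ be the span of the graphs with at least $n$ brackets. We put
$$
\wh{\QH}_R=\varprojlim\QH_R/F^n,\qquad \wh{\PH}_R=\prod_n\PH_n\otimes R.
$$

\begin{defin}
A {\rm quantization formula} over $(R,\hbar)$ is a prop morphism $Q:\Hopf\to\wh{\PH}_R$ which takes each generator to its namesake plus terms of positive degree, and such that $Q(m)-Q(m)^{\op}=\hbar P$ modulo terms of degree $\geq2$.

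A {\rm quantization morphism} is a prop morphism $Q:\QH_R\to\wh{\PH}_R$ which takes each generator, $P$ included, to its namesake plus terms of higher degree.
\end{defin}

A quantization morphism restricts to a quantization formula. The next lemma is the argument of \cite{EE}, with the filtration by brackets in place of the $\hbar$-adic one.

\begin{lemma}\label{lemma:hensel}
A quantization morphism extends to an isomorphism $\wh{\QH}_R\to\wh{\PH}_R$.
\end{lemma}

\Pf The classes of the generators in $\gr_F\QH_R$ satisfy the relations of $\PH$. This gives a surjection $\SC:\PH_R\to\gr_F\QH_R$. As $\gr Q\circ\SC=\id$, both $\SC$ and $\gr Q$ are bijective. Hence $Q$ is bijective on completions. \eop

\subsection{The ring $\La$}

The Minkowski numbers are $M(n)=\prod_pp^{a_p(n)}$, where
$$
a_p(n)=\sum_{i\geq0}\Big\lfloor\frac{n}{p^i(p-1)}\Big\rfloor=k+v_p(k!),\qquad k=\Big\lfloor\frac n{p-1}\Big\rfloor .
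$$
For $n\geq1$, the ratio $a_p(n)/n$ is less than $p/(p-1)^2$, and it tends to this number. The function $a_p$ is superadditive, and $v_p((n+1)!)\leq n/(p-1)$. It follows that
\begin{equation}\label{div}
M(i)M(j)\mid M(i+j),\qquad (n+1)!\mid M(n),\qquad 2^nn!\mid M(n).
\end{equation}
In particular,
$$
\La=\bigoplus_{n\geq0}\ZZ\,\frac{\hbar^n}{M(n)}
$$
is a graded subring of $\QQ[\hbar]$. We say that $w\in R$ {\it has divided powers} if there are $w_i\in R$ with $w_0=1$, $w_1=w$ and $w_iw_j=\binom{i+j}{i}w_{i+j}$.

\begin{lemma}\label{lemma:La}
Condition (\ref{star}) holds if and only if the morphism $\ZZ[\hbar]\to R$ extends to $\La$.
\end{lemma}

\Pf Since $p^kk!$ divides $M(k(p-1))$, the element $\hbar^{p-1}/p$ has divided powers in $\La$. This proves one implication.

For the other, let $\La'$ be the $\ZZ[\hbar]$-algebra with generators $y_{p,i}$ ($p$ prime, $i\geq0$) and relations
$$
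py_{p,0}=\hbar^{p-1},\qquad py_{p,i+1}=y_{p,i}^p.
$$
It maps to $\QQ[\hbar]$. In $\La'\otimes\ZZ_{(p)}$, the generators attached to the other primes can be eliminated. So this ring is spanned by the monomials $\hbar^r\prod_iy_{p,i}^{k_i}$ with $0\leq r<p-1$ and $0\leq k_i<p$. There is one such monomial in each degree $n=r+(p-1)\sum k_ip^i$, and its image is $\hbar^n/p^{a_p(n)}$. This holds for all $p$, so $\La'=\La$.

If $w$ is as in (\ref{star}), then $w_{p^i}^p$ equals $pw_{p^{i+1}}$ times an integer. Suitable integer multiples $y_{p,i}$ of the $w_{p^i}$, starting with $y_{p,0}=w$, therefore satisfy the relations of $\La'$. \eop

\section{Denominators of associators}

An associator over a field $\KK\supset\QQ$ is a group-like series $\Phi=\sum\Phi_n$ in noncommuting variables $x,y$, which satisfies Drinfeld's equations with parameter $1$. We recall the facts that we need.

(A1) (\cite[Section 5]{Dr}) Associators exist over $\QQ$. They form a torsor over a prounipotent group with graded Lie algebra $\grt=\prod_n\grt_n$ defined over $\QQ$. For $\psi\in\grt_n\otimes\KK$, the element $\exp\psi$ acts by the exponential of the operator $D_\psi(f)=\partial_\psi f+f\psi$, where $\partial_\psi$ is the derivation $x\mapsto[\psi,x]$, $y\mapsto0$. If two associators agree below degree $n$, their difference in degree $n$ lies in $\grt_n\otimes\KK$.

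(A2) (\cite[Section 3.2]{APS}) For each prime $p$ there is an associator over $\QQ_p$ such that $p^{a_p(n)}\Phi_n$ has coefficients in $\ZZ_p$ for all $n$. We call such associators {\it admissible}.

(A3) (see \cite{En}) For even $n\geq2$, the coefficient $c_n$ of $x^{n-1}y$ in any associator is $\pm B_n/(2\cdot n!)$, where $B_n$ is the Bernoulli number.

The rational associators of \cite{APS} are obtained from (A2) by approximation, and have exponents $\lfloor pn/(p-1)^2-1/(p-1)\rfloor\geq a_p(n)$. We carry out the approximation without loss.

\begin{thm}\label{thm:assoc}
(a) There is a rational associator such that $M(n)\Phi_n$ has integer coefficients for all $n$.

(b) If $n$ is even, then in any associator over $\QQ_p$, some coefficient of $\Phi_n$ has valuation $\leq-a_p(n)$.
\end{thm}

\Pf (a) Let $G_n$ be the lattice of elements of $\grt_n$ with integer coefficients. If $\chi\in G_n\otimes\ZZ_p$, then $D_\chi$ preserves $p$-integrality and raises degrees by $n$. Since $v_p(k!)\leq a_p(kn)$ and $a_p$ is superadditive, $\exp\chi$ preserves admissibility.

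Suppose that a rational associator $\Psi$ agrees below degree $n$ with an admissible associator $\Phi^{(p)}$, for every $p$. By (A1) and (A2), this can be arranged for $n=1$. The element $\psi_p=\Phi^{(p)}_n-\Psi_n$ lies in $\grt_n\otimes\QQ_p$. It lies in $G_n\otimes\ZZ_p$ for almost all $p$, because $a_p(n)=0$ for $p>n+1$.

As $\QQ/\ZZ=\oplus_p\QQ_p/\ZZ_p$, there is $\psi\in\grt_n$ such that $\psi-\psi_p\in G_n\otimes\ZZ_p$ for all $p$. Replace $\Psi$ by $\exp(\psi)\Psi$, and $\Phi^{(p)}$ by $\exp(\psi-\psi_p)\Phi^{(p)}$. They now agree in degree $n$ as well, and the lower degrees are unchanged. The limit of the associators $\Psi$ has the required property.

(b) The coefficients of a group-like series are multiplicative for the shuffle product, and the $k$th shuffle power of a nonempty word is divisible by $k!$. So for even $j$, the number $c_j^kc_2^r/k!$ is an integer combination of the coefficients of $\Phi_{jk+2r}$. We have $c_2=\pm1/24$.

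For $p=2,3$, write $n=2k$. Then $c_2^k/k!$ has valuation $-a_p(n)$.

For $p\geq5$, write $n=k(p-1)+2r$ with $0\leq2r<p-1$. The von Staudt--Clausen theorem gives $v_p(c_{p-1})=-1$. So $c_{p-1}^kc_2^r/k!$ has valuation $-k-v_p(k!)=-a_p(n)$. \eop

There is no analogue of (b) for odd $n$, since even associators exist \cite{Dr}.

\section{Dequantization of Hopf algebras}

\subsection{Nerves}

We recall two results of Pulmann and \v Severa. Let $\BrCom$ (resp., $\Com$) be the free braided (resp., symmetric) strict monoidal category on a commutative algebra $\bullet$, with product $\mu:\bullet^2\to\bullet$. Let $\cC$ be a symmetric monoidal category. A braided lax monoidal functor $N:\BrCom\to\cC$, with coherence morphisms $c$, is called a {\it nerve} if the unit maps $1\to N(1)\to N(\bullet)$ and the maps
$$
s_n=N(\id\otimes\mu^{\otimes n-2}\otimes\id)\circ c:\ N(\bullet^2)^{\otimes n-1}\to N(\bullet^n),\qquad n\geq2,
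$$
are invertible.

(N1) (\cite[Section 3, Theorem 3.4]{PS}) The assignment $N\mapsto H=N(\bullet^2)$ is an equivalence between nerves and Hopf algebras with invertible antipode in $\cC$. The product of $H$ is $N((\mu\otimes\mu)\sigma_2)\circ c$, where $\sigma_2$ crosses the two middle strands of $\bullet^4$. The other structure maps are composed of values of $N$, coherence morphisms, and inverses of the above maps.

If $H$ is commutative, its nerve factors through $\Com$. One has then $N(\bullet^n)=H^{\otimes n-1}$ and $s_n=\id$. The coherence morphisms and the values of $N$ are composed of Hopf operations.

(N2) (\cite[Section 5]{PS}) Let $\cC$ be $\QQ$-linear, and let $H$ be a Poisson Hopf algebra in $\cC$. Its nerve extends to a linear functor $N$ on the category $\iCom$, which is obtained from $\Com$ by adjoining chords $t_{ij}\in\End(\bullet^n)$. An associator $\Phi$ makes $\iCom[[\hbar]]$ into a braided monoidal category. The braiding is the flip times $e^{\hbar t/2}$ and the associativity constraint is $\Phi(\hbar t,\hbar t')$, where $t,t'$ denote sums of chords.

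In this category $\bullet$ is still a commutative algebra, whence a braided monoidal functor $U_\Phi:\BrCom\to\iCom[[\hbar]]$. The composite $N_\hbar=N\circ U_\Phi$ is a nerve in $\cC[[\hbar]]$. Its Hopf algebra $H_\hbar$ deforms $H$, and the chords can be normalized so that $m_\hbar-m_\hbar^{\op}=\hbar P+O(\hbar^2)$.

\subsection{Quantization over $\La$}

For $d=0,1$, let $\cL_d$ be the set of series
$$
\sum_{n\geq0}\frac{\hbar^n}{M(n)}\,x_n,\qquad x_n\in\PH_{n+d}(k,l),
$$
in any bidegree $(k,l)$. As $\PH$ is torsion-free, $\cL_d$ embeds both in $\wh{\PH}_\La$ and in $(\PH\otimes\QQ)[[\hbar]]$. By (\ref{div}), $\cL_0$ is closed under composition and tensor product, $\cL_1$ is a bimodule over it, and $\hbar\cL_1\subset\cL_0$. An element of $\cL_0$ with constant term $\id$ is invertible in $\cL_0$.

\begin{prop}\label{prop:exist}
There is a quantization morphism $Q_\La$ over $(\La,\hbar)$, which takes the generators of $\Hopf$ to $\cL_0$ and takes $P$ to $\cL_1$.
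\end{prop}

\Pf Apply (N2) to the generating object of $\cC=\PH\otimes\QQ$, with $\Phi$ as in Theorem \ref{thm:assoc}(a). The Hopf algebra $H_\hbar$ defines a morphism $Q:\Hopf\to(\PH\otimes\QQ)[[\hbar]]$.

{\it The operators $N(t_{ij})$ lie in the lattice $\PH_1$.} Let $\gamma_{ij}$ be the standard pure braid. Then $N_\hbar(\gamma_{ij})=\id+\hbar N(t_{ij})+O(\hbar^2)$. Let $N^u$ be the nerve of the generating object of $\Hopf$, normalized by $s_n=\id$. By (N1), the nerves $Q\circ N^u$ and $N_\hbar$ are isomorphic. The isomorphism is given by the maps $s_n$ of $N_\hbar$, which are the identity modulo $\hbar$.

Again by (N1), $N^u(\gamma_{ij})-\id$ vanishes in the commutative quotient of $\Hopf$. It is thus an integer combination of graphs containing $m-m^{\op}$. Its image under $Q$ is $\hbar x+O(\hbar^2)$ with $x\in\PH_1$, and so $N(t_{ij})=x$.

{\it The Hopf operations lie in $\cL_0$.} The values and coherence morphisms of $U_\Phi$ are composed of morphisms of $\Com$ and of series $e^{\pm\hbar t/2}$ and $\Phi(\hbar t,\hbar t')^{\pm1}$. By the previous step, the choice of $\Phi$ and (\ref{div}), $N$ takes all of these to $\cL_0$. So the values and coherence morphisms of $N_\hbar$ lie in $\cL_0$, and so do the inverses of the $s_n$ and of the unit maps. The claim follows from (N1).

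{\it The commutator lies in $\hbar\cL_1$.} Let $\beta$ be the braiding of $\bullet^2$ with $\bullet^2$. Since $N_\hbar$ is braided, $m_\hbar^{\op}=N_\hbar((\mu\otimes\mu)\sigma_2\beta)\circ c$. Commutativity of $\bullet$ gives $(\mu\otimes\mu)\sigma_1\sigma_3=\mu\otimes\mu$. Hence
$$
m_\hbar-m_\hbar^{\op}=N_\hbar((\mu\otimes\mu)\sigma_2)\circ(\id-N_\hbar(\gamma))\circ c,\qquad
\gamma=\sigma_2^{-1}\sigma_1\sigma_3\sigma_2\beta .
$$
The braid $\gamma$ is pure, so it is a product of conjugates of the $\sigma_i^{\pm2}$. Therefore $N_\hbar(\gamma)$ is a product of $\cL_0$-conjugates of the operators $e^{\pm\hbar N(t_{i,i+1})}$. These belong to $\id+\hbar\cL_1$, because $(n+1)!$ divides $M(n)$. So $N_\hbar(\gamma)\in\id+\hbar\cL_1$.

We can now set $Q(P)=(m_\hbar-m_\hbar^{\op})/\hbar\in\cL_1$. Its constant term is $P$. The relations of $\QH$ hold in $(\PH\otimes\QQ)[[\hbar]]$, where $\hbar$ can be cancelled. Hence they hold in $\wh{\PH}_\La$. \eop

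\subsection{The obstruction}

\begin{prop}\label{prop:obstr}
If there is a quantization formula over $(R,\hbar)$, then (\ref{star}) holds.
\end{prop}

\Pf Let $V=\ZZ[x,y]$, and write $\lb f$ for $f\in V$ viewed in the symmetric algebra $S(V)$. Consider the Hopf algebra
$$
H=\ZZ[K^{\pm1},K'^{\pm1},L^{\pm1}]\otimes S(V),
$$
where $K,K',L$ are group-like and $V$ is primitive. Define a biderivation by
$$
\{K,\lb f\}=K\lb{xf},\quad\{K',\lb f\}=K'\lb{yf},\quad
\{K,L\}=KL\lb x,\quad\{K',L\}=K'L\lb y,
$$
and antisymmetry, the other brackets of generators being zero. The Jacobi identity and the compatibility with $\Delta$ are immediate on generators. So $H$ is a Poisson Hopf algebra.

Give $K,K',L$ weight $0$, and give $\lb f$ weight $\deg f$ for homogeneous $f$. The bracket raises weights by one. A quantization formula $Q$ thus defines a Hopf algebra structure on the weight completion $\wh H$ of $H\otimes R$. Denote its product by $*$.

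{\it Step 1: the coproduct is not deformed.} An operation of positive degree vanishes on any tensor product of group-like elements whose mutual brackets are all zero. Indeed, such elements come from a group algebra with zero bracket. In particular, $*$ is the usual product on such elements, and its unit is $1$.

Apply this to the group-like element $ge^{s\lb f}$ of $(H\otimes\QQ)[[s]]$, where $g$ is a monomial in $K^{\pm1},K'^{\pm1},L^{\pm1}$. The elements $g\lb f^k$ span $H\otimes\QQ$, and $H$ is torsion-free. So every element of $\PH_n(1,l)$ with $n>0$ acts by zero on $H$, hence on $H\otimes R$. It follows that $Q(\Delta)$ acts as $\Delta$.

{\it Step 2: divided powers.} Let $H_1\subset H$ be the Poisson Hopf subalgebra generated by $K^{\pm1}$, $L^{\pm1}$ and the $\lb{x^j}$, $j\geq1$. By Step 1, $K^{-1}*(KL)$ is group-like in the completion of $H_1\otimes R$. Its part of weight zero is $L$. A group-like element of a tensor product of coalgebras is the tensor product of its two projections. So
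\begin{equation}\label{E}
K^{-1}*(KL)=L\cdot E,\qquad E=1+\sum_{j\geq1}\vp_j\lb{x^j}+\text{nonlinear terms},
\end{equation}
where $E$ is a group-like series in the $\lb{x^j}$, with coefficients in $R$. Setting all variables except $\lb{x^j}$ to zero gives a group-like series in one primitive variable. Its coefficients are divided powers of $\vp_j$.

{\it Step 3: linearization.} Put $\vp(z)=1+\sum_j\vp_jz^j$. Let $(g,z)$ be one of $(K,x)$, $(K',y)$, $(KK',x+y)$. Over $\ZZ[e]/(e^2)$, there is a morphism of Poisson Hopf algebras from $H_1$ to $H$ given by
$$
K\mapsto g,\qquad L\mapsto1+e\lb f,\qquad\lb{x^j}\mapsto e\lb{z^jf}.
$$
Apply it to (\ref{E}) and use $g*g^{-1}=1$. The coefficient of $e$ gives
\begin{equation}\label{lin}
g\lb f=g*\lb{\vp(z)f}.
\end{equation}
Starting from $(KL)*K^{-1}$, we get in the same way $g\lb f=\lb{\tilde\vp(z)f}*g$, for some $\tilde\vp\in1+zR[[z]]$. Both identities extend to $f\in R[[x,y]]$. Therefore
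\begin{equation}\label{conj}
\lb f*g=g*\lb{\rho(z)f},\qquad\rho=\vp/\tilde\vp.
\end{equation}
Since $K*\lb1-\lb1*K=\hbar K\lb x$ up to weight $\geq2$, we have $\rho(z)=1-\hbar z+O(z^2)$.

{\it Step 4: a functional equation.} The group-like elements $K(1+e\lb x)$ and $K'(1+e\lb y)$ have bracket $eKK'(\lb{xy}-\lb{yx})=0$. By Step 1, their $*$-product is their usual product. Thus $K*K'=KK'$ and
$$
(K\lb x)*K'+K*(K'\lb y)=KK'\lb{x+y}.
$$
Put $\psi(z)=z\vp(z)$. Using (\ref{lin}) and (\ref{conj}), and cancelling $KK'$, we find
$$
\psi(x)\rho(y)+\psi(y)=\psi(x+y).
$$
The coefficient of $y$ gives $\psi'=1-\hbar\psi$. This means that $(j+1)\vp_j=-\hbar\vp_{j-1}$, with $\vp_0=1$. So $p!\,\vp_{p-1}=(-\hbar)^{p-1}$. The element $w=(-1)^{p-1}(p-1)!\,\vp_{p-1}$ satisfies $pw=\hbar^{p-1}$, and it has divided powers by Step 2. \eop

\begin{remark}
Over $\QQ$, we find $\vp(z)=(1-e^{-\hbar z})/\hbar z$. This is the series which occurs in Gutt's star product \cite{Gu}, on which the example is modelled. The appearance of Minkowski numbers in the powers of series of this kind is known, see \cite{Ch}.
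\end{remark}

\subsection{The isomorphism result}

\begin{thm}\label{thm:main}
Let $R$ be a commutative ring and let $\hbar\in R$. The following are equivalent:

(a) there is a quantization formula over $(R,\hbar)$;

(b) there is a quantization morphism over $(R,\hbar)$;

(c) for each prime $p$, $\hbar^{p-1}=pw$ for some $w\in R$ having divided powers;

(d) the morphism $\ZZ[\hbar]\to R$ extends to $\La$.

Every quantization morphism extends to an isomorphism $\wh{\QH}_R\to\wh{\PH}_R$.
\end{thm}

\Pf The implication (b)$\Rightarrow$(a) is clear. Proposition \ref{prop:obstr} gives (a)$\Rightarrow$(c), and Lemma \ref{lemma:La} gives (c)$\Rightarrow$(d). Base change of $Q_\La$ gives (d)$\Rightarrow$(b). The last statement is Lemma \ref{lemma:hensel}. \eop

\subsection{Modules over complete rings}

Let $R$ be complete and separated for the powers of a finitely generated ideal $I$, possibly zero. We work with $I$-adically complete modules and completed tensor products.

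\begin{thm}\label{thm:mod}
Let $\phi:\La\to R$ be a ring morphism such that $\phi(\hbar^n/M(n))\to0$. For every complete $R$-module $A$, $Q_\La$ induces a bijection between the Poisson Hopf structures and the quasicommutative Hopf structures on $A$. These bijections form an isomorphism of categories, which does not change the operations modulo $\phi(\La_{\geq1})$. The same holds for co-Poisson and quasicocommutative Hopf algebras.
\end{thm}

\Pf Let $\bar\La=\La/\La_{\geq n}$. The series of Proposition \ref{prop:exist} become finite over $\bar\La$, and define a morphism $\QH_{\bar\La}\to\PH_{\bar\La}$. Modulo the nilpotent ideal $\La_{\geq1}/\La_{\geq n}$, this morphism is the identity of $\PH$. By Nakayama's lemma it is surjective. In each bidegree its target is free, so its kernel is a direct summand. This kernel vanishes modulo the same ideal, hence is zero.

For each $k$, we have $\phi(\La_{\geq n})\subset I^k$ when $n$ is large. We obtain compatible isomorphisms $\QH_{R/I^k}\simeq\PH_{R/I^k}$. Applying them, or their opposites, to the modules $A/I^kA$ proves the theorem. \eop

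\begin{cor}
Let $R$ be an $\FF_p$-algebra. A quantization formula exists over $(R,\hbar)$ if and only if $\hbar^{p-1}=0$. In this case the categories of Poisson and of quasicommutative Hopf algebras over $R$ are isomorphic, and so are their dual versions.
\end{cor}

\Pf The condition is necessary by (c). If it holds, send the generators $y_{p,i}$ of $\La$ to $0$; the images of the other generators are forced. This morphism kills $\La_{\geq p-1}$, so Theorem \ref{thm:mod} applies with $I=0$. \eop

\begin{cor}\label{cor:radius}
Let $\cO$ be a complete valuation ring of rank one and mixed characteristic, with $v(p)=1$. A quantization formula exists over $(\cO,\hbar)$ if and only if $v(\hbar)\geq p/(p-1)^2$. If the inequality is strict, Theorem \ref{thm:mod} applies with $I=(p)$. In the case of equality, no formula converges on all $p$-adically complete Poisson Hopf algebras.
\end{cor}

\Pf Condition (d) says that $nv(\hbar)\geq a_p(n)$ for all $n$. The first two statements follow from the behaviour of $a_p(n)/n$.

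In the case of equality, $v(\vp_{p-1})=1/(p-1)$. The coefficient of $L\lb{x^{p-1}}^k$ in (\ref{E}) is $\vp_{p-1}^k/k!$, and it comes from the term of degree $k(p-1)$ of the formula. These coefficients do not tend to zero. So the series for $K^{-1}*(KL)$ diverges in the $p$-adic completion of $H\otimes\cO$. \eop

\section{Dequantization of QUE algebras}

\subsection{A Milnor--Moore theorem}

Let $\cO$ be a complete discrete valuation ring of characteristic zero, with uniformizer $\pi$ and odd residue characteristic $p$. We set $v(p)=1$ and fix a nonzero $\hbar\in\pi\cO$. All algebras and Lie bialgebras in this section are topologically free $\cO$-modules, of any rank. For such modules, a quasicocommutative Hopf algebra is just a Hopf algebra which is cocommutative modulo $\hbar$.

A {\it QUE algebra} is a Hopf algebra $A$ such that $A/\hbar A\simeq U(\A_0)$, for some Lie algebra $\A_0$ which is free as an $\cO/\hbar$-module. We denote completed enveloping algebras by $\wh U(\A)$.

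\begin{lemma}\label{lemma:MM}
If $v(\hbar)>1$, every cocommutative QUE algebra $B$ has the form $\wh U(\A)$.
\end{lemma}

\Pf For $b\in\ker\eps$, put $db=\Delta b-b\otimes1-1\otimes b$. By the PBW theorem, the coalgebra $B/\hbar B$ is a polynomial coalgebra on an ordered basis $(\bar x_i)$ of $\A_0$.

By Lazard's lemma \cite{La}, the normalized symmetric $2$-cocycles of a polynomial coalgebra over a $\ZZ_{(p)}$-algebra are spanned by the coboundaries and by the integral polynomials $p^{-1}d(\bar x_i^{p^j})$. (The lemma is usually stated for one variable. The general case follows because commutative extensions of $\mathbb G_a^n$ by $\mathbb G_a$ are additive in the first argument.) So $p$ times any such cocycle is a coboundary.

Lift $\bar x_i$ to $x_i\in\ker\eps$. Suppose that $dx_i=hc$ with $0\neq h\in\hbar\cO$; initially we may take $h=\hbar$. Then $c$ is a symmetric cocycle, so $pc\equiv db$ modulo $\hbar$ for some $b\in\ker\eps$. The element $x_i'=x_i-(h/p)b$ is congruent to $x_i$ modulo $\pi$, and $dx_i'$ is divisible by $h\hbar/p$. Since $v(\hbar/p)>0$, iteration converges to a primitive element $\xi_i\equiv x_i$ modulo $\pi$.

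The ordered monomials in the $\xi_i$ form a topological basis of $B$. So $B$ is a completed polynomial coalgebra on the $\xi_i$. As $\cO$ is torsion-free, $\A=\Prim B$ is the closed span of the $\xi_i$. By the PBW theorem, $\wh U(\A)\to B$ is an isomorphism. \eop

\begin{lemma}\label{lemma:ex}
If $1/p<v(\hbar)\leq1$, there is a commutative and cocommutative QUE algebra which is not of the form $\wh U(\A)$.
\end{lemma}

\Pf Let $\ell(u)=(p/\hbar)u+u^p$. In any topologically free commutative $\cO$-algebra,
$$
\frac{\ell(u+\hbar G)-\ell(u)}p=G+\sum_{i=1}^p\frac{\hbar^i}{p}\binom piu^{p-i}G^i .
$$
The coefficients in the sum lie in $\pi\cO$, so this is a bijective function of $G$. Since $p$ divides $\ell(x)+\ell(y)-\ell(x+y)$, there is a unique $F(x,y)\equiv x+y$ modulo $\hbar$ in the completion of $\cO[x,y]$ such that $\ell(F)=\ell(x)+\ell(y)$.

The map $\ell$ is injective on each class modulo $\hbar$. It follows that $F$ is a commutative group law, with unit $0$ and inverse $-x$. It makes the completion $B$ of $\cO[x]$ into a QUE algebra.

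A primitive element $z$ of $B$ satisfies $z(0)=0$ and $z'(x)\,\partial_yF(x,0)=z'(0)$. It is therefore proportional to $\ell(x)$. As $\ell$ is monic of degree $p$, the primitive elements do not generate $B/\pi B$. \eop

\subsection{The equivalence}

Assume that $v(\hbar)>p/(p-1)^2$. If $\A$ is a Lie bialgebra, its cobracket extends uniquely to a co-Poisson structure on $\wh U(\A)$. Let $U_\hbar(\A)$ be the Hopf algebra which corresponds to it by Theorem \ref{thm:mod}.

\begin{thm}\label{thm:QUE}
The functor $\A\mapsto U_\hbar(\A)$ is fully faithful. It is an equivalence between Lie bialgebras over $\cO$ and QUE algebras if and only if $v(\hbar)>1$.
\end{thm}

\Pf We have $\Prim\wh U(\A)=\A$, so $\wh U$ is fully faithful. The first statement follows from Theorem \ref{thm:mod}.

Let $v(\hbar)>1$. As $p$ is odd, $a_p(n)\leq n-1$ for $n\geq1$. So $\hbar$ divides $\hbar^n/M(n)$, and the correspondence of Theorem \ref{thm:mod} changes nothing modulo $\hbar$. In particular, $U_\hbar(\A)$ is a QUE algebra.

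Conversely, a QUE algebra corresponds to a co-Poisson Hopf algebra $(B,\delta)$ in which $B$ is a cocommutative QUE algebra. By Lemma \ref{lemma:MM}, $B=\wh U(\A)$. For $a\in\A$, the co-Leibniz identity reads $(\Delta\otimes\id)\delta(a)=\delta(a)^{1,3}+\delta(a)^{2,3}$. With antisymmetry, this gives $\delta(a)\in\A\wh\otimes\A$. So $\A$ is a Lie bialgebra, and the given algebra is $U_\hbar(\A)$.

Finally, let $v(\hbar)\leq1$, and take $B$ as in Lemma \ref{lemma:ex}. Being cocommutative, it corresponds to $(B,\delta=0)$. So it is not in the essential image. \eop

\begin{remark}
For $R=\KK[[\hbar]]$ with $\KK\supset\QQ$, the hypothesis of Theorem \ref{thm:mod} is automatic, and symmetric cocycles are coboundaries. The same proof then gives the equivalence of \cite{EK2,EE}.
\end{remark}

\section{Structure results for the props}

\subsection{A basis of $\PH$}

The conilpotent version of the classical prop is described over $\QQ$ in \cite[Section 6]{EE}. We need a description over $\ZZ$, with the antipode as a generator.

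Fix a bidegree $(k,l)$. For $N\geq0$, let $\mathfrak f^{\geq2}$ be the derived subalgebra of the free Lie algebra over $\QQ$ on $z_1,\ldots,z_N$. Let $\cP_N$ be the multilinear part of $S(\mathfrak f^{\geq2})^{\otimes l}$. It has a standard basis, formed by products of left-normed brackets, each beginning with its letter of least index.

Consider pairs $(\mathbf w,\theta)$, where $\theta$ belongs to this basis and $\mathbf w=(w_1,\ldots,w_k)$ is a tuple of reduced words in $g_1^{\pm1},\ldots,g_l^{\pm1},z_1,\ldots,z_N$. We require that each $z_s$ occur exactly once in $\mathbf w$, and that the $z_s$ occur in increasing order.

Such a pair defines an element of $\PH(k,l)$ as follows. Split the $i$th input by the iterated coproduct, with one piece for each letter of $w_i$. A piece marked $g_j$ is multiplied into the $j$th output. So is the antipode of a piece marked $g_j^{-1}$. The pieces marked $z_s$ are substituted in $\theta$, whose $j$th tensor factor is multiplied into the $j$th output.

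\begin{prop}\label{prop:free}
The elements $(\mathbf w,\theta)$ form a homogeneous $\ZZ$-basis of $\PH(k,l)$.
\end{prop}

\Pf The antipode of a commutative Hopf algebra is an involutive algebra morphism and coalgebra antimorphism. The axioms also give, over $\ZZ$,
$$
\{Sa,b\}=-S(a_1)\{a_2,b\}S(a_3),\qquad S\{a,b\}=-\{Sa,Sb\}.
$$
Using the second identity and (\ref{rel}), we rewrite any graph as a combination of graphs in which coproducts and counits come first, antipodes next, and products and brackets last.

By the first identity, the Leibniz rule and induction on the number of brackets, each output becomes a sum of products of three kinds of factors: pieces of the inputs, antipodes of pieces, and Lie monomials in pieces without antipode. Antisymmetry and the Jacobi identity bring the Lie monomials to standard form. The antipode axiom cancels the subwords $g_j^{\pm1}g_j^{\mp1}$. So the $(\mathbf w,\theta)$ span $\PH(k,l)$.

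To prove independence, let $W$ be a finite dimensional $\QQ$-vector space. Let $H$ be the free Poisson algebra on $\End(W)^*$, localized at the determinant. It is a Poisson Hopf algebra for the matrix coproduct. As a commutative algebra, it is $\QQ[GL(W)]\otimes S(\mathfrak f_W^{\geq2})$, where $\mathfrak f_W$ is the free Lie algebra on $\End(W)^*$.

Fix $N$, and choose $G_1,\ldots,G_l\in GL(W)$ and $Z_1,\ldots,Z_N\in\End(W)$. Map $H^{\otimes l}$ to $S(\mathfrak f^{\geq2})^{\otimes l}$ by evaluating the $j$th copy of $\QQ[GL(W)]$ at $G_j$, and by applying the Lie morphism induced by $\xi\mapsto\sum_s\xi(Z_s)z_s$ to $\mathfrak f_W^{\geq2}$. Then project to $\cP_N$. Restricting operations to $(\End(W)^*)^{\otimes k}$, we obtain a linear map
$$
\PH(k,l)\to\End(W)^{\otimes k}\otimes\cP_N .
$$
It kills the pairs whose number of letters $z_s$ differs from $N$. It takes any other pair to
$$
\sum_{\tau\in\mathfrak S_N}\Big(\bigotimes_{i=1}^kw_i(G_1,\ldots,G_l,Z_{\tau(1)},\ldots,Z_{\tau(N)})\Big)\otimes\theta(z_{\tau(1)},\ldots,z_{\tau(N)}).
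$$
Only finitely many words occur in a given linear relation. Since free groups are residually finite, there is a finite quotient of the free group on the $g_j$ and $z_s$ in which these words, and their images under all $\tau$, are distinct whenever they are distinct as words. Let $W$ be its regular representation, and let $G_j,Z_s$ be the actions of $g_j,z_s$.

The permuted tuple determines both $\mathbf w$ and $\tau$, because the $z_s$ occur in $\mathbf w$ in increasing order. So the tensors in parentheses are linearly independent as $(\mathbf w,\tau)$ varies. The terms with $\tau=1$ then show that all coefficients of the relation vanish. \eop

\subsection{Flatness}

It is shown in \cite{EE} that over $\KK[[\hbar]]$, the quantum prop is a flat deformation of the classical one. Unlike the existence of a quantization morphism, this needs no condition on the base.

\begin{cor}
For every pair $(R,\hbar)$, the morphism $\SC:\PH_R\to\gr_F\QH_R$ is an isomorphism.
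\end{cor}

\Pf Let first $R=\ZZ[\hbar]$. We know that $\SC$ is surjective. Its composite with $\gr Q_\La$ is the map $\PH\otimes\ZZ[\hbar]\to\PH\otimes\La$, which is injective by Proposition \ref{prop:free}. So $\SC$ is an isomorphism, and the modules $F^n/F^{n+1}$ are free over $\ZZ[\hbar]$. Each step of the filtration is therefore a direct summand, and the general case follows by base change. \eop

\end{document}
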